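\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[Fluctuation boundaries without monotonicity or symmetry]
{Lifshitz tails and localization at fluctuation boundaries
without monotonicity or symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

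\begin{abstract}
We prove a dichotomy for the bottom $E_0$ of the spectrum of continuum random
Schr\"odinger operators in dimension $d\ge2$ with arbitrary i.i.d.\ bounded,
compactly supported single site potentials. If all periodic configurations
have the same ground state energy, the integrated density of states satisfies
$N(E_0+\eps)\ge c\,\eps^{d/2}$. In every other case
$N(E_0+\eps)\le\exp(-c|\log\eps|^d)$, and this bound is optimal. In the second
case we prove spectral and dynamical localization near $E_0$ for analytically
parametrized disorder with a bounded density. As an application, the
non-overlapping random displacement model is localized for every bounded
displacement density and every bounded single site potential outside an
explicit class, for which there is no Lifshitz tail. No symmetry and no small
parameter are needed.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}

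Following Lifshitz, one divides the spectral edges of a disordered medium into
\emph{stable} and \emph{fluctuation} boundaries, see \cite{PF}. Near an edge
of the second kind the spectrum is produced by rare regions of the medium, and
one expects a very small density of states and localized eigenfunctions.

Boutet de Monvel, Naboko, Stollmann and Stolz \cite{BNSS} turned this picture
into a hypothesis with two parts. First, a reference configuration has its
spectrum strictly above the almost sure ground state energy $E_0$. Second, a
large box is unlikely to have an eigenvalue close to $E_0$. From this they
derived localization for Anderson models with non-negative single site
potentials. For stationary models of this monotone type, localization near
$E_0$ is now known for all non-degenerate bounded couplings \cite{BK,GK}.

Much less is known without monotonicity, in particular for structural
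disorder such as random displacements of the atoms. The usual proofs of
Lifshitz tails compare the random operator with a configuration of minimal
energy, and in general no such configuration is known. The results we are
aware of avoid this difficulty in one of two ways. Either there is a small
parameter \cite{K1,K2,GhK}, or the single site potentials are reflection
symmetric, so that minimizers can be found by Neumann decoupling
\cite{BLS1,BLS2,KN1,KN2}. For finitely many symmetric single site potentials,
Klopp and Nakamura \cite{KN2} found a necessary and sufficient condition for
Lifshitz tails. Building on this, Klopp, Loss, Nakamura and Stolz \cite{KLNS}
proved localization for the random displacement model. They need a smooth
potential which is symmetric in every coordinate, and displacements which
reach all corners of a cube. Displacements distributed uniformly in a ball,
for example, are not covered.

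We show that in dimension $d\ge2$ the first part of the hypothesis of
\cite{BNSS}, for a periodic reference configuration, implies the second part
in every i.i.d.\ model. The proof uses no information on minimizers. We then
deduce localization for a class of models which includes random
displacements.

\subsection{Results}

We write $\Lambda_L(x)$ for the open cube of side $L$ centered at $x$, and
$\Lambda_L=\Lambda_L(0)$. The indicator function of a set $B$ is $\chi_B$, and
$\chi_x=\chi_{\Lambda_1(x)}$. The Dirichlet restriction of $H$ to $\Lambda$ is
$H^\Lambda$. Throughout, $d\ge2$ and the following holds.
\begin{enumerate}[{(A}1)]
\item $V_0$ is real, bounded and $\Z^d$-periodic.
\item The single site potentials $\omega_n$, $n\in\Z^d$, are i.i.d.\ random
elements of $L^2(\R^d;\R)$ with $|\omega_n|\le v_{\max}\chi_{\Lambda_r}$ for
some constants $v_{\max}$ and $r$. We set
\[
V_\omega=V_0+\sum_{n\in\Z^d}\omega_n(\cdot-n),\qquad H_\omega=-\Delta+V_\omega .
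\]
\end{enumerate}
Let $\cS\subset L^2$ be the support of the law of $\omega_0$. A
\emph{configuration} is an element of $\cS^{\Z^d}$. Put
\[
E(\omega)=\inf\sigma(H_\omega),\qquad E_0=\inf_{\omega\in\cS^{\Z^d}}E(\omega).
\]
Testing with compactly supported functions shows that $E(\omega)=E_0$ almost
surely, and that the infimum may be restricted to periodic configurations.
The integrated density of states $N(E)$ is the limit of
$L^{-d}\,\EE\operatorname{tr}\chi_{(-\infty,E]}(H_\omega^{\Lambda_L})$. By
Dirichlet bracketing it is also the supremum over $L\in\N$.

We call $E_0$ \emph{stable} if all periodic configurations have the same
ground state energy. Otherwise there is a periodic configuration $F$ with
$E(F)>E_0$, and we call $E_0$ a \emph{fluctuation boundary}. To verify the
latter it suffices to compare two periodic operators; the value of $E_0$ is
not needed.

\begin{thm}\label{T1}
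Let $d\ge2$ and assume \emph{(A1), (A2)}. There is $c>0$ such that the
following holds for all sufficiently small $\eps>0$.
\begin{enumerate}[\rm(a)]
\item If $E_0$ is stable, then $N(E_0+\eps)\ge c\,\eps^{d/2}$.
\item If $E_0$ is a fluctuation boundary, then
$N(E_0+\eps)\le\exp(-c|\log\eps|^d)$, and for all $L\ge1$ and $x\in\R^d$
\begin{equation}\label{tail}
\PP\bigl(\inf\sigma(H_\omega^{\Lambda_L(x)})\le E_0+\eps\bigr)
\le L^d\exp(-c|\log\eps|^d).
\end{equation}
\end{enumerate}
\end{thm}

For localization we require some regularity of the disorder.
\begin{enumerate}[{(A}1)]
\addtocounter{enumi}{2}
\item $\omega_n=v(s_n)$, where the $s_n$ are i.i.d.\ with a bounded density
vanishing outside a compact convex set $S\subset\R^\nu$, and each $v(s)$
vanishes outside $\Lambda_1$. There are bi-Lipschitz homeomorphisms $\Phi_s$,
$s\in S$, of $\overline{\Lambda_1}$ which fix the boundary pointwise, such
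that $\det D\Phi_s\ge c>0$ and the maps
\[
s\mapsto D\Phi_s,\qquad s\mapsto (V_0+v(s))\circ\Phi_s
\]
extend to holomorphic $L^\infty$-valued functions near $S$.
\end{enumerate}
No smoothness in $x$ is involved. For instance, one may take $V_0=0$ and
$v(s)=q\circ\Phi_s^{-1}$ with any bounded $q$. This describes an obstacle
which is randomly shifted, rotated or deformed inside its cell.

\begin{thm}\label{T2}
Let $d\ge2$, assume \emph{(A1)--(A3)}, and let $E_0$ be a fluctuation
boundary. Then there is $\delta>0$ such that, with $I=[E_0,E_0+\delta]$:
\begin{enumerate}[\rm(a)]
\item Almost surely $H_\omega$ has only point spectrum in $I$, and the
corresponding eigenfunctions decay exponentially.
\item For every $p>0$ and every compact $B\subset\R^d$,
\[
\EE\Bigl(\sup_{t>0}\bigl\||x|^p\,\ee^{-\mathrm{i}tH_\omega}
\chi_I(H_\omega)\chi_B\bigr\|\Bigr)<\infty .
\]
\end{enumerate}
\end{thm}

Theorem~\ref{T1} is proved in Section~\ref{S2}. Instead of looking for the
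best configuration, we construct a finite pattern which is never optimal:
whatever surrounds it, the ground state energy can be lowered by a local
change. Since no configuration has energy below $E_0$, a state with energy
near $E_0$ must be small at every occurrence of the pattern. The pattern is a
sparse array of defects in $F$. The main work is Proposition~\ref{master},
which shows that no positive Bloch solution for $F$ is insensitive to all
defects.

Theorem~\ref{T2} is proved in Section~\ref{S3}. In Sections~\ref{S4} and
\ref{S5} we determine exactly when $E_0$ is stable for Bernoulli potentials
of arbitrary sign and for the random displacement model. This gives
localization for the latter without any symmetry (Theorem~\ref{T4}). Known
results which we use are stated in the appendix.

\subsection{Remarks}

(i) \emph{The bound in Theorem~\ref{T1}(b) is optimal.} Take
$\beta\in C_c^\infty(-\frac12,\frac12)$ with $\int\beta>0$, and let
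\[
\omega_n(x)=\chi_{\Lambda_1}(x)\sum_{i=1}^d\bigl(\beta(x_i)^2+s_{n,i}\beta'(x_i)\bigr)
\]
with independent fair signs $s_{n,i}$. The quadratic form of $H_\omega$ is
\[
\sum_{n,i}\int_{\Lambda_1(n)}|\partial_i\phi-s_{n,i}\beta(x_i-n_i)\phi|^2\ge0 .
\]
If $s_{n,i}$ depends only on $n_i$, all integrands vanish for a positive
function $\phi$ of product form. For $s_{n,i}=-1$ when $n_i>0$ and $+1$
otherwise, this $\phi$ decays exponentially. Hence $E_0=0$. Prescribing these
signs in a cube of odd side $R$ gives $N(\ee^{-cR})\ge R^{-d}2^{-dR^d}$, so
$N(\eps)\ge\exp(-C|\log\eps|^d)$. If all signs are $+1$, then $\phi$ is a
Bloch solution with non-zero exponent, and the ground state energy is positive
by Appendix~\ref{AF}. Thus $E_0$ is a fluctuation boundary. In particular, the
stretched exponential bound of \cite{KN2} does not survive the loss of
symmetry.

(ii) \emph{Theorem~\ref{T1} fails for $d=1$.} The one-dimensional Bernoulli
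displacement model of \cite{BLS2} has periodic configurations of different
energies, but $N(E_0+\eps)\ge c|\log\eps|^{-2}$.

(iii) Theorem~\ref{T1} allows every law, but Theorem~\ref{T2} does not. For
non-monotone models with discrete laws we obtain the initial length scale
estimate and no Wegner estimate, so we do not prove localization for them. In
the stable case we make no claim about the spectral type.

\section{Lifshitz tails at fluctuation boundaries}\label{S2}

In this section we prove Theorem~\ref{T1}. Subtracting a constant from $V_0$,
we assume $E_0=0$, so that
\begin{equation}\label{pos}
\cE_\omega(\phi):=\int|\nabla\phi|^2+V_\omega\phi^2\ge0
\quad\text{for every configuration }\omega .
\end{equation}
All functions are real. A \emph{solution for $\omega$} is a solution of
$H_\omega\psi=0$ on all of $\R^d$. We use the standard facts (P1)--(P4) of
Appendix~\ref{AP}.

Until the proof of part (a) at the very end, $F$ is a fixed configuration with
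period lattice $\Gamma=b\Z^d$ and $E(F)>0$. Let $G=H_F^{-1}$. Let
$\psi_k=\ee^{k\cdot x}u_k$, $k\in\R^d$, be the positive Bloch functions of
Appendix~\ref{AF}, with $H_F\psi_k=\lambda(k)\psi_k$ and $\psi_k(0)=1$. Put
\[
K=\{\lambda\ge0\},\qquad \Xi=\{\lambda=0\}=\partial K,\qquad
|x|_K=\max_{k\in \Xi}k\cdot x .
\]
The set $K$ is compact, symmetric and strictly convex, with $0$ in its
interior. Since $d\ge2$, $\Xi$ is a connected real analytic hypersurface. The
positive solutions for $F$ are the functions
\begin{equation}\label{martin}
h=\int_\Xi\psi_k\,\dd\mu(k),\qquad\mu\ne0\text{ a finite positive measure.}
\end{equation}

We begin with a weak form of the Green function asymptotics of \cite{MT}. We
include a proof, as our potentials are merely bounded.

\begin{lem}\label{green}
For every cube $B$ we have $G\chi_B(x)\le C\ee^{-|x|_K}$, and
\[
g(n):=\|\chi_BG\chi_{B+n}\|=o(\ee^{-|n|_K})\quad\text{as }n\to\infty\text{ in }\Gamma .
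\]
\end{lem}

\begin{proof}
We claim that for $k\in\Xi$, $n\in\Gamma$ and $R\ge1$
\begin{equation}\label{time}
G(\psi_k\chi_{\Lambda_R(n)})\le CR\,\psi_k .
\end{equation}
By translation we may take $n=0$. Let $p=(1-1/R)k$. By concavity
$\lambda(p)\ge\lambda(0)/R$, and $C_1^{-1}\psi_k\le\psi_p\le C_1\psi_k$ on
$\Lambda_R$ with $C_1$ independent of $R$ and $k$. The supersolution
$w=\min(\psi_p,C_1\psi_k)$ therefore satisfies
$H_Fw\ge cR^{-1}\psi_k\chi_{\Lambda_R}$, and (P4) gives \eqref{time}.

Let $u=G\chi_B$. By \eqref{time}, $u\le C\psi_k$ for all $k\in\Xi$, which is
the first assertion. By the symmetry of $G$, also
$\int_{\Lambda_R(n)}u\psi_k\le CR$. For large $n$ and $f$ supported in $B+n$,
Harnack's inequality gives
\[
\|\chi_BGf\|\le C\langle\chi_B,G|f|\rangle=C\langle u,|f|\rangle\le Cu(n)\|f\| .
\]
If the second assertion fails, there are thus $n_j\to\infty$ and $k_j\to k$
in $\Xi$ with $\ee^{k_j\cdot n_j}u(n_j)\ge c$. A subsequence of
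$\ee^{k_j\cdot n_j}u(\cdot+n_j)$ converges to a positive solution
$h\le C\psi_{-k}$ for $F$. By \eqref{martin}, $h$ is a multiple of
$\psi_{-k}$. Hence $cR^d\le\int_{\Lambda_R}h\psi_k\le CR$ for all $R\ge1$,
which is impossible for $d\ge2$.
\end{proof}

A \emph{defect} is a configuration $D$ which differs from $F$ at finitely
many sites. We write $W_D=V_D-V_F$. A subscript $n\in\Gamma$ on a function
or operator denotes its translate, as in $f_n=f(\cdot-n)$. For large
$n\in\Gamma$ there is a defect consisting of two copies of $D$, with
potential $V_F+W_D+(W_D)_n$. The next lemma rests on the familiar fact that
two distant critical wells bind, cf.\ \cite{KS}.

\begin{lem}\label{nozero}
$E(D)>0$ for every defect $D$.
\end{lem}

\begin{proof}
The essential spectrum of $H_D$ starts at $E(F)$. So if $E(D)=0$, there is a
positive $\phi\in H^2$ with $H_F\phi=-W\phi$, where $W=W_D$. For a cube
$B\supset\supp W$, (P4) gives $cG\chi_B\le\phi\le CG\chi_B$. If $p$ is in the
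interior of $K$, then $\phi\psi_p$ decays exponentially, and Green's formula
yields
\[
-\int W\phi\psi_p=\lambda(p)\int\phi\psi_p
\ge c\lambda(p)\int\psi_pG\chi_B=c\int_B\psi_p\ge c' .
\]
Letting $p$ tend to $\Xi$ and using \eqref{martin}, we get
$\int W\phi h\le-c'h(0)$ for every positive solution $h$ for $F$. Every limit
point of $\phi_n/\phi(-n)$ as $n\to\infty$ is such a solution. Hence
$\beta(n):=\int W\phi\phi_n\le-c\,\phi(-n)$ for large $n$. Moreover,
$\beta(n)=-\langle H_F\phi,\phi_n\rangle$ is even in $n$. For the defect made
of two copies of $D$, the energy of $\phi+\phi_n$ is
\[
2\beta(n)+\int W(\phi_n^2+\phi_{-n}^2)
\le-c\bigl(\phi(n)+\phi(-n)\bigr)+C\bigl(\phi(n)^2+\phi(-n)^2\bigr).
\]
This is negative for large $n$, contradicting \eqref{pos}.
\end{proof}

For a defect $D$ and solutions $h,h'$ for $F$ we can now define
\[
T_D=W_D-W_DH_D^{-1}W_D,\qquad h^D=h-H_D^{-1}W_Dh,\qquad
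t_D(h,h')=\langle h,T_Dh'\rangle .
\]
The operator $T_D$ is bounded and symmetric, and it acts in $L^2(\supp W_D)$.
The function $h^D$ is a solution for $D$, and
\begin{equation}\label{LS}
W_Dh^D=T_Dh,\qquad h^D=h-GW_Dh^D .
\end{equation}
If $h>0$, then $h^D>0$, by (P4) and because $h\notin L^2$. We will see that
$t_D(h,h)$ is the energy needed to insert $D$ in the presence of $h$. The
following result is the core of the proof.

\begin{prop}\label{master}
There are defects $D_1,\dots,D_m$ such that
\[
\min_{k\in\Xi}\ \max_{1\le i\le m}|t_{D_i}(\psi_k,\psi_k)|>0 .
\]
\end{prop}

\begin{proof}
By continuity and compactness it suffices to show that no $k\in\Xi$ satisfies
\begin{equation}\label{neutral}
t_D(\psi_k,\psi_k)=0\quad\text{for all defects }D .
\end{equation}
We assume \eqref{neutral} and deduce that $\inf_\omega E(\omega)>0$, which
contradicts $E_0=0$.

\subsubsection*{Step 1}
\emph{For every defect $D$ we have $t_D(\psi_k,\psi_{-k})=0$.}

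Write $W=W_D$, $T=T_D$ and $f=T\psi_k$. Define $g(n)$ with a cube containing
$\supp W$. For large $n\in\Gamma$ let $D'$ be the defect with potential
$V_F+W+W_n$. Put $a=\ee^{k\cdot n}$, $s=W\psi_k^{D'}$ and
$s'=W_n\psi_k^{D'}$. By \eqref{LS}, $\psi_k^{D'}=\psi_k-Gs-Gs'$, and hence
\[
s=f-TGs',\qquad s'=af_n-T_nGs .
\]
Since $g(n)a^{\pm1}\to0$, this implies $\|s\|\le C$ and $\|s'\|\le Ca$. By
\eqref{neutral} for $D$, $\psi_k$ is orthogonal to $f$ and $f_n$. So
\eqref{neutral} for $D'$ reads
\begin{align*}
0=\langle\psi_k,s+s'\rangle&=-\langle f,Gs'\rangle-a\langle f_n,Gs\rangle\\
&=-2a\langle f,Gf_n\rangle+\langle f,GT_nGs\rangle+a\langle f_n,GTGs'\rangle .
\end{align*}
It follows that
\[
|\langle f,Gf_n\rangle|\le Cg(n)^2(a+a^{-1})\le C\ee^{-2|n|_K+|k\cdot n|}.
\]
Let $k'\in\Xi\setminus\{\pm k\}$. Both points $\frac12(k'\pm k)$ are in the
interior of $K$. Therefore
\[
\Sigma(p)=\sum_{n\in\Gamma}\ee^{p\cdot n}\langle f,Gf_n\rangle
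\]
is bounded for $p$ near $k'$.

We now compute $\Sigma(p)$ for $p$ in the interior of $K$. The function
$y=\ee^{-p\cdot x}\sum_n\ee^{p\cdot n}Gf_n$ is $\Gamma$-periodic. It solves
$L(p)y=\sum_n(\ee^{-p\cdot x}f)_n$, where
$L(p)=\ee^{-p\cdot x}H_F\ee^{p\cdot x}$ acts on $\R^d/\Gamma$. Since $0$ is
an algebraically simple eigenvalue of $L(k')$,
\[
L(p)^{-1}=\frac{u_p\langle u_{-p},\cdot\,\rangle}
{\lambda(p)\langle u_{-p},u_p\rangle}+O(1)\quad\text{as }p\to k' .
\]
With $A(p)=\int f\psi_p$ we obtain
\[
\Sigma(p)=\frac{A(p)A(-p)}{\lambda(p)\langle u_{-p},u_p\rangle}+O(1).
\]
As $\lambda(p)\to0$, this forces $A(k')A(-k')=0$. By continuity the product
vanishes on all of $\Xi$. Both factors are real analytic and $\Xi=-\Xi$ is
connected, so $A=0$ on $\Xi$. In particular $A(-k)=0$, as claimed.

\subsubsection*{Step 2}
Since $k\ne0$, one of the vectors $e=\pm be_i\in\Gamma$ satisfies
$k\cdot e>0$. We fix it.

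\emph{Let $v=ne$, $n\in\N$. Let $\omega$ be a $v$-periodic configuration which
equals $F$ outside a tube of finite radius around $\R e$. Then there are
$\tau\ge k\cdot v$ and a Lipschitz function $\theta$ such that
\begin{equation}\label{hardy}
|\nabla\theta|\le C_0,\qquad\theta(\cdot+v)=\theta+\tau,\qquad
\int\phi^2|\nabla\theta|^2\le\cE_\omega(\phi)
\end{equation}
for all compactly supported $\phi\in H^1$. Here $C_0$ is the constant of
\emph{(P2)}, which does not depend on $\omega$ or $n$.}

The other constants in this step may depend on $\omega$ and $v$, but not on
the large integer $J$. Let $D$ be the defect which equals $\omega$ at the
sites $z$ with $0\le z\cdot v\le J|v|^2$, and $F$ elsewhere. Put
\[
\theta_J=\tfrac12\log\bigl(\psi_k^D/\psi_{-k}^D\bigr).
\]
Then $|\nabla\theta_J|\le C_0$. Applying (P3) to both solutions and using the
triangle inequality, we get
\begin{equation}\label{hardyJ}
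\int\phi^2|\nabla\theta_J|^2\le\cE_D(\phi).
\end{equation}
This is the usual construction of a Hardy weight from two positive solutions,
see \cite{DFP}. We use Step~1 to show that $\theta_J$ grows along the tube.

Let $B$ be the set of points within a fixed distance $\ge1$ of the segment
$[0,Jv]$, chosen so that $B\supset\supp W_D$. Let $U=C\chi_B$ with
$U\ge |W_D|+\chi_B$, and put
\[
\tilde\psi=\psi_{-k}-(H_F+U)^{-1}U\psi_{-k}=\psi_{-k}-GU\tilde\psi .
\]
On $B$ we have $k\cdot x\ge-C$, so $\psi_{-k}\le C_2\psi_k$ there. By (P4)
for $H_F+U$,
\[
0\le\tilde\psi\le\psi_{-k},\qquad
\psi_{-k}-C_2\psi_k\le\tilde\psi\le\psi_{-k}^D .
\]
Hence $\tilde\psi(-j_0v)\ge1$ for some $j_0$ independent of $J$, and
Harnack's inequality gives $\psi_{-k}^D(0)\ge\tilde\psi(0)\ge c$. By
\eqref{LS}, the symmetry of $G$ and Step~1,
\[
\int_B\tilde\psi\,\psi_k^D\le\int\tilde\psi\,(U-W_D)\psi_k^D
=\int U\tilde\psi\,\psi_k-t_D(\psi_k,\psi_{-k})\le CJ .
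\]
So $\psi_k^D(0)\le CJ$, and $\theta_J(0)\le C\log J$. The same argument at the
other end of the tube, with $k$ and $-k$ interchanged, gives
$\theta_J(Jv)\ge Jk\cdot v-C\log J$.

Now consider the averages
\[
\bar\theta_J(x)=\frac1J\sum_{j=0}^{J-1}\bigl(\theta_J(x+jv)-\theta_J(jv)\bigr).
\]
A subsequence converges locally uniformly to a function $\theta$ with
$|\nabla\theta|\le C_0$. Since
\[
\bar\theta_J(x+v)-\bar\theta_J(x)=J^{-1}\bigl(\theta_J(Jv)-\theta_J(0)\bigr)+O(|x|/J),
\]
the difference $\theta(\cdot+v)-\theta$ is a constant $\tau\ge k\cdot v$. For
compactly supported $\phi$ we have $\cE_D(\phi_{jv})=\cE_\omega(\phi)$ for
all but a bounded number of $j\in\{0,\dots,J-1\}$. So the last part of
\eqref{hardy} follows from \eqref{hardyJ} by convexity and weak lower
semicontinuity.

\subsubsection*{Step 3}
\emph{We have $\inf_\omega E(\omega)>0$.}

For $n\ge1$ let $\cC_n$ be the set of compactly supported Lipschitz functions
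$\phi$ such that $\phi(x)\phi(x+je)=0$ for all $x$ and all integers $j\ge n$.
Let $m_n$ be the infimum of $\cE_\omega(\phi)/\|\phi\|^2$ over all
configurations $\omega$ and all $0\ne\phi\in\cC_n$. Then $m_n$ decreases to
$\inf_\omega E(\omega)$. It therefore suffices to prove
\begin{equation}\label{rec}
m_1>0,\qquad m_n\le(1+Cn^{-2})\,m_{n+1}\quad(n\ge1).
\end{equation}

Let $n\ge0$, $\phi\in\cC_{n+1}$, and let $\omega$ be any configuration. Put
$\rho=r+2b+2$. Call $z\in\Z^d$ \emph{deep} if
$\{\phi=0\}\cap\Lambda_\rho(z)$ has measure less than $\frac12$, and
\emph{shallow} otherwise. Let $Y$ be the union of the $\Lambda_\rho(z)$ over
all shallow $z$. Take a positive solution $\psi$ for $\omega$ and apply the
Poincar\'e inequality to $\phi/\psi$ on each of these cubes. By (P2) and (P3),
\begin{equation}\label{shallow}
\int_Y\phi^2\le C\int\psi^2|\nabla(\phi/\psi)|^2=C\cE_\omega(\phi).
\end{equation}
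If $j\ge n$, then $z$ and $z+je$ cannot both be deep. Otherwise $\phi$ would
be non-zero on more than half of $\Lambda_1(z)$ and on more than half of
$\Lambda_1(z+(j+1)e)$, contrary to $\phi\in\cC_{n+1}$. For $n=0$ this says
that all sites are shallow, so \eqref{shallow} gives $m_1>0$.

Now let $n\ge1$ and $v=ne$. There are finitely many deep sites, and no two of
them are congruent modulo $\Z v$. So there is a $v$-periodic configuration
$\omega'$ which equals $\omega$ at the deep sites, and equals $F$ on all
congruence classes without a deep site. Let $\theta$ be given by Step~2 for
$\omega'$. Let $\zeta(x)$ be the minimum of $1$ and the distance from $x$ to
the union of the $\Lambda_r(z)$, $z$ shallow. Then $\zeta=1$ outside $Y$, and
$V_{\omega'}=V_\omega$ wherever $\zeta\ne0$. By \eqref{hardy}, (P3) and
\eqref{shallow},
\[
\int\phi^2|\nabla\theta|^2\le\cE_\omega(\zeta\phi)+C_0^2\int_Y\phi^2
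\le2\cE_\omega(\phi)+C\int_Y\phi^2\le C\cE_\omega(\phi),
\]
with $C$ independent of $n$, $\omega$ and $\phi$.

Choose smooth functions $\eta_i$, $i\in\Z$, on $\R$ with $\sum\eta_i^2=1$ and
$\sum(\eta_i')^2\le Cn^{-2}$, each supported in an interval shorter than
$nk\cdot e$. Since $\theta(x+ne)-\theta(x)\ge nk\cdot e$, the functions
$\phi^{(i)}=\eta_i(\theta)\phi$ belong to $\cC_n$. The IMS formula gives
\[
m_n\|\phi\|^2\le\sum_i\cE_\omega(\phi^{(i)})
\le\cE_\omega(\phi)+\frac C{n^2}\int\phi^2|\nabla\theta|^2
\le\Bigl(1+\frac C{n^2}\Bigr)\cE_\omega(\phi).
\]
This proves \eqref{rec}, and with it the proposition.
\end{proof}

We have no control over the sign of $t_{D_i}(\psi_k,\psi_k)$. If it is
negative we will insert $D_i$, and if it is positive we will remove $D_i$. For
this we need a pattern in which all the defects, and an empty place, are
exposed to almost the same Bloch solution. We say that $h$ is
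\emph{$\eps$-close to $k$} if $h=\int_\Xi\psi_p\,\dd\mu(p)$ for a probability
measure $\mu$ with $\int|p-k|\,\dd\mu(p)\le\eps$.

\begin{lem}\label{array}
Let $D_0,\dots,D_m$ be defects and $\eps>0$. There is a sequence of defects
$P_M$ with the following property. For any positive solutions $\Psi_M$ for
$P_M$ there are a subsequence, a point $k\in\Xi$ and points
$z_{i,M}\in\Gamma$ such that, for $i=0,\dots,m$,
\begin{enumerate}[\rm(i)]
\item $P_M$, shifted by $-z_{i,M}$, eventually agrees with $D_i$ on each
bounded set;
\item positive multiples of $\Psi_M(\cdot+z_{i,M})$ converge in
$C^1_{\rm loc}$ to $h_i^{D_i}$, where $h_i$ is $\eps$-close to $k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s=m+1$ and $Y=\{0,\dots,s(J+1)\}^d$, with $J$ to be fixed below. For large
$M\in b\N$ let $P_M$ carry at each point $My$, $y\in Y$, a translate $D^y$ of
$D_i$, where $i\equiv y_1$ modulo $s$. Write $W^y=W_{D^y}$ and $\Psi=\Psi_M$.
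The function $h=\Psi+\sum_yGW^y\Psi$ is a solution for $F$. It is non-negative
by (P4), and it is non-zero because $\Psi\notin L^2$ by Lemma~\ref{nozero}.
Let $\mu$ be its measure in \eqref{martin}.

We first show that the defects decouple. Since $\Psi-h^{D^y}\in L^2$,
\[
\Psi-h^{D^y}=-\sum_{y'\ne y}H_{D^y}^{-1}W^{y'}\Psi
=-\sum_{y'\ne y}\bigl(1-H_{D^y}^{-1}W^y\bigr)GW^{y'}\Psi .
\]
Let $A=\max_y\Psi(My)/h(My)$. By \eqref{martin},
$h(My')\le\ee^{|M(y'-y)|_K}h(My)$. So by Lemma~\ref{green} and Harnack's
inequality, for every fixed cube $B$ the right side has norm $o(1)Ah(My)$ in
$L^2(B+My)$ as $M\to\infty$. The norm of $h^{D^y}$ there is at most $Ch(My)$.
Thus $A\le C+o(1)A$. Hence $A$ is bounded, and
\begin{equation}\label{decouple}
h(My)^{-1}(\Psi-h^{D^y})(\cdot+My)\to0\quad\text{in }L^2_{\rm loc}.
\end{equation}

The function $h(\cdot+My)/h(My)$ is represented by the probability measure
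$\dd\mu_y(p)=\ee^{Mp\cdot y}\dd\mu(p)/h(My)$. Consider
\[
\varphi(y)=M^{-1}\log\int\ee^{Mp\cdot y}\dd\mu(p),\qquad y\in\R^d .
\]
This function is convex and $\nabla\varphi\in K$. Its second differences
$\varphi(y+se_j)+\varphi(y-se_j)-2\varphi(y)$ are non-negative, and their sum
along a row of $s\Z^d$ in direction $e_j$ telescopes to at most $Cs$. So at
some $y^*\in s\{1,\dots,J\}^d$ all $d$ of them are at most $\beta:=Cs/J$.
Let $p^*=\nabla\varphi(y^*)$, and let $\tilde\varphi$ be $\varphi$ minus its
tangent at $y^*$. Then $0\le\tilde\varphi\le\beta$ at the points
$y^*\pm se_j$, and hence on their convex hull. For $y=y^*+ie_1$ with
$0\le i\le m$ we get
\[
\int\ee^{\pm M(p-p^*)\cdot e_j}\dd\mu_y(p)
=\ee^{M(\tilde\varphi(y\pm e_j)-\tilde\varphi(y))}\le\ee^{M\beta}.
\]
By Jensen's inequality, $\int|p-p^*|\,\dd\mu_y\le d(\beta+M^{-1}\log2)$.
Replacing $p^*$ by a nearest point $k_M\in\Xi$ at most doubles this bound.
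Fix $J$ so that $2d\beta\le\eps$. Pass to a subsequence along which $y^*$ is
constant and $k_M$ and the $\mu_y$ converge. With $z_{i,M}=M(y^*+ie_1)$, the
assertions follow from \eqref{decouple} and (P2).
\end{proof}

A \emph{move} consists of a finite set $Z$ of sites, new values in $\cS$ for
these sites, and a function $\xi\in C_c^\infty(\R^d)$. It \emph{lies in}
$\Lambda$ if $\Lambda$ contains $\supp\xi$ and all $\Lambda_r(z)$, $z\in Z$.
A move turns a configuration $\omega$ into a configuration $\omega'$. Its
\emph{cost} for a local solution $\psi$ of $H_\omega\psi=E\psi$ is
\[
Q=\cE_\omega(\xi)-E\|\xi\|^2+\int(V_{\omega'}-V_\omega)(\psi+\xi)^2 .
\]
This is the change in $\cE-E\|\cdot\|^2$ when $(\omega,\psi)$ is replaced by
$(\omega',\psi+\xi)$. For a fixed move, $Q$ is continuous in $E$, in $\psi$
under locally uniform convergence, and in $\omega$ under sitewise convergence
in $L^2$.

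\begin{prop}\label{pattern}
There are a defect $P$, $R\in\N$ and $\eta>0$ with the following property.
Suppose that $\|\omega_n-P(n)\|_2<\eta$ for all sites $n\in\Lambda_R$, where
$P(n)$ is the value of $P$ at $n$. Let $0\le E\le\eta$, and let $\psi>0$ solve
$H_\omega\psi=E\psi$ in $\Lambda_R$. Then there is a move in $\Lambda_R$ with
\[
Q\le-\eta\,\psi(0)^2,\qquad\|\xi\|\le\eta^{-1}\psi(0).
\]
\end{prop}

\begin{proof}
Call a configuration together with a positive solution \emph{improvable} if
some move has negative cost at $E=0$. Let $h$ be a positive solution for $F$
and $D$ a defect, with $W=W_D$. To insert $D$ into $(F,h)$, take $\xi=h^D-h$.
Then $H_F\xi=-Wh^D$, so
\[
Q=-\int Wh^D(h^D-h)+\int W(h^D)^2=t_D(h,h).
\]
To remove $D$ from $(D,h^D)$, take $\xi=h-h^D$. Then $H_D\xi=Wh$, so
\[
Q=\int Wh(h-h^D)-\int Wh^2=-t_D(h,h).
\]
In both cases $\xi$ can be approximated in $H^1$ by test functions. Hence
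$(F,h)$ is improvable if $t_D(h,h)<0$, and $(D,h^D)$ is improvable if
$t_D(h,h)>0$.

Take $D_1,\dots,D_m$ from Proposition~\ref{master} and $D_0=F$. If $\eps$ is
small, then for each $k\in\Xi$ there is an $i$ such that $t_{D_i}(h,h)$ is
non-zero and has the same sign for all $h$ which are $\eps$-close to $k$. Let
$P_M$ be given by Lemma~\ref{array}. Suppose that every $P_M$ has a positive
solution which is not improvable. By the continuity of $Q$, none of the limits
$(D_i,h_i^{D_i})$ is improvable. Thus
$t_{D_i}(h_i,h_i)\le0\le t_{D_i}(h_0,h_0)$ for all $i$, a contradiction. So
for some $P=P_M$ every positive solution is improvable.

Suppose that the assertion fails for this $P$ with $R=j$ and $\eta=1/j$, for
every $j\in\N$. Normalize the offending functions by $\psi(0)=1$. By (P2), a
subsequence converges to a positive solution for $P$. A move of negative cost
for this limit has the required properties for large $j$, a contradiction.
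\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
(b) Call $z\in R\Z^d$ \emph{marked} if $\|\omega_{z+n}-P(n)\|_2<\eta$ for all
sites $n\in\Lambda_R$. These events are independent and have the same positive
probability. Let $\ell$ be a multiple of $R$, and group the cubes
$\Lambda_R(z)$ into blocks of side $\ell$. By domain monotonicity we may
replace $\Lambda_L(x)$ by a larger cube $\Lambda$ made of at most $CL^d$
blocks. With probability at least $1-CL^d\ee^{-c\ell^d}$, each of these blocks
contains a marked point. We claim that then
\begin{equation}\label{gap}
E:=\inf\sigma(H_\omega^\Lambda)\ge\ee^{-C\ell}.
\end{equation}
Choosing $\ell$ as a small constant times $|\log\eps|$ then gives
\eqref{tail}.

To prove \eqref{gap} we may assume $E\le\eta$. Let $\psi>0$ be the normalized
ground state, and let $\Sigma$ be the sum of $\psi(z)^2$ over the marked
$z\in\Lambda$. By Harnack's inequality $\Sigma\le C$. Perform the moves of
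Proposition~\ref{pattern} at all these points at once, and put
$\psi'=\psi+\sum_z\xi_z$. The moves lie in disjoint cubes, so their costs add
up, and $\|\psi'\|\le C$. By \eqref{pos},
\[
-CE\le\cE_{\omega'}(\psi')-E\|\psi'\|^2\le-\eta\Sigma .
\]
On the other hand, $\|\nabla\psi\|\le C$. By the Poincar\'e inequality, a
boundary layer of $\Lambda$ of small fixed width carries at most half of
$\|\psi\|^2$. On the remaining cube $|\nabla\log\psi|\le C$. As every block
contains a marked point, $\frac12\le\ell^d\ee^{C\ell}\Sigma$. This proves
\eqref{gap}.

To bound $N$, take a periodic partition of unity $\sum\zeta_j^2=1$ subordinate
to cubes of side $L\approx\eps^{-1/2}$ with bounded overlap, such that
$\sum|\nabla\zeta_j|^2\le C\eps$. By the IMS formula and the min-max
principle, the number of eigenvalues up to $\eps$ in a large box is at most the
total number of Dirichlet eigenvalues up to $C'\eps$ of those cubes which meet
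the box. Each cube has at most $CL^d$ such eigenvalues. Hence \eqref{tail}
gives $N(\eps)\le CL^d\exp(-c|\log C'\eps|^d)$, which is the asserted bound.

(a) Let $L\ge r$ be an integer. Extend the restriction of $\omega$ to
$\{1,\dots,4L\}^d$ periodically. By stability, the resulting operator on the
torus $\R^d/4L\Z^d$ has lowest eigenvalue $0$. By the IMS formula, one of the
$4^d$ cubes $\Lambda_{2L}(z)$, $z\in L\Z^d/4L\Z^d$, has a Dirichlet eigenvalue
at most $CL^{-2}$. The operator in each of these cubes has the same law as
$H_\omega^{\Lambda_{2L}}$. Hence $N(CL^{-2})\ge4^{-d}(2L)^{-d}$.
\end{proof}

\section{The proof of Theorem~\ref{T2}}\label{S3}

Theorem~\ref{T1} provides the initial estimate for a multiscale analysis. We
obtain the Wegner estimate within the induction, from Cartan's lemma. For
lattice models this idea is due to Bourgain \cite{Bo}, following \cite{BGS};
see also \cite{Kr,ESS}. In our setting the dependence on $s_n$ becomes
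analytic only after a change of variables, and then it is not relatively
compact. The next lemma deals with this.

We keep $E_0=0$ and consider energies $|E|\le1$. An \emph{$L$-box} is an open
cube of side $L\in\N$ made of cells $\Lambda_1(n)$, $n\in\Z^d$. We write
$\bs=(s_n)$ and $R^\Lambda(\bs)=(H_\omega^\Lambda-E)^{-1}$, with
$\|R^\Lambda\|=\infty$ if $E$ is an eigenvalue.

\begin{lem}\label{cartan}
There is $a_0$ such that the following holds for all $a\ge a_0$ and all boxes
$\Lambda$. Let $X$ be a set of at most $a$ sites in $\Lambda$, and suppose that
$\|R^\Lambda(\bs^*)\|\le\ee^a$ for some $\bs^*\in S^{\Z^d}$. Fix $s_n=s_n^*$
for $n\notin X$, and let the $s_n$, $n\in X$, be random. Then
\[
\PP\bigl(\|R^\Lambda(\bs)\|>\exp(a^{d+5})\bigr)\le\ee^{-a}.
\]
\end{lem}

\begin{proof}
We may assume $X\ne\emptyset$. Change variables by $\Phi_{s_n}$ in each cell.
The form of $H_\omega^\Lambda-E$ becomes
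$\int\mathsf a\nabla u\cdot\nabla\bar u+\mathsf b|u|^2$, where
\[
\mathsf a=(\det D\Phi)\,(D\Phi)^{-1}(D\Phi)^{-T},\qquad
\mathsf b=(\det D\Phi)(V_\omega\circ\Phi-E).
\]
It defines an operator $\cA(\bs)\colon H_0^1(\Lambda)\to H^{-1}(\Lambda)$ with
\[
C^{-1}\|R^\Lambda(\bs)\|\le\|\cA(\bs)^{-1}\|\le C(1+\|R^\Lambda(\bs)\|).
\]
By (A3) there is a complex $\varrho$-neighborhood $S_\varrho$ of $S$ on which
the coefficients are holomorphic and bounded, with
$\operatorname{Re}\mathsf a\ge c$. We regard $\cA$ as a function of
$z\in S_\varrho^X$. All constants below are independent of $\Lambda$, $X$, $E$
and $a$.

Put $\cA_*=\cA(\bs^*)$, $B(z)=\cA(z)-\cA_*$ and
$w(x)=\exp(-\dist(x,\bigcup_{n\in X}\Lambda_1(n)))$. Note that
$B(z)u=B(z)(wu)$. Fix $\gamma$ so large that $\cA(z)+\gamma$ and
$w(\cA_*+\gamma)w^{-1}$ are uniformly coercive. On $H^{-1}$ we have
\[
\cA(z)\cA_*^{-1}=(\cA(z)+\gamma)(\cA_*+\gamma)^{-1}+B(z)\cK,\qquad
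\cK=\gamma(\cA_*+\gamma)^{-1}\cA_*^{-1}.
\]
The first term has a uniformly bounded inverse. We show that the second is
small on a subspace of controlled codimension. For $f\in H^{-1}$ and
$y=\cA_*^{-1}f=(\cA_*+\gamma)^{-1}(f+\gamma y)$, coercivity gives
\[
\|B(z)\cK f\|\le C\|wy\|_2,\qquad\|wy\|_{H^1}\le C(\|f\|+\|wy\|_2).
\]
Divide the cells within distance $2a$ of $X$ into cubes of side $h$. Require
$wy$ to have mean zero on each of them. This defines a subspace of functions
$f$ of codimension at most $Ch^{-d}a^{d+1}$. Let $1-\Pi$ be the orthogonal
projection onto it. On this subspace the Poincar\'e inequality gives
$\|wy\|_2\le Ch\|wy\|_{H^1}+C\ee^{-a}\|f\|$. For small $h$ we conclude that
$\|B(z)\cK(1-\Pi)\|\le C(h+\ee^{-a})$.

Fix a small $h$ and take $a_0$ large. Then
\[
\cA(z)\cA_*^{-1}=Z(z)\bigl(1+Y(z)\Pi\bigr),\qquad Y(z)=Z(z)^{-1}B(z)\cK ,
\]
where $Z$ is holomorphic, $\|Z^{-1}\|\le C$ and $\|Y\|\le C\ee^a$. Let
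$\mathcal D(z)=\det(1+\Pi Y(z)\Pi)$. By Cramer's rule, with $A=Ca^{d+2}$,
\[
\mathcal D(\bs^*)=1,\qquad|\mathcal D(z)|\le\ee^A,\qquad
\|\cA(z)^{-1}\|\le\ee^A/|\mathcal D(z)| .
\]
Apply Cartan's estimate (Appendix~\ref{AC}) on each segment from $\bs^*$ to the
boundary of the convex set $S^X$, and integrate in polar coordinates. This
shows that $|\mathcal D|<\ee^{-a^2A}$ only on a subset of $S^X$ of relative
volume at most $C\nu a\,\ee^{-ca^2}$. As the density is bounded, this set has
probability at most $C^a\ee^{-ca^2}\le\ee^{-a}$. Outside it,
$\|R^\Lambda\|\le C\ee^{(1+a^2)A}\le\exp(a^{d+5})$.
\end{proof}

Call an $L$-box $\Lambda$ \emph{good} at $E$ if
$\|R^\Lambda\|\le\exp(L^{1/8})$ and
$\|\chi_xR^\Lambda\chi_y\|\le\exp(-L^{1/2})$ for all sites $x,y\in\Lambda$
with $|x-y|_\infty\ge L/10$. Otherwise call it \emph{bad}. We fix
\[
\alpha=9(d+1)(d+5),\qquad J=40\alpha,\qquad\kappa_0=8\alpha d,
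\]
and relate two scales by $\ell=\lfloor L^{1/\alpha}\rfloor$. For large $L$ we
have $\ell^\alpha\le L\le\ell^{2\alpha}$.

\begin{lem}\label{det}
Let $L$ be large and $\Lambda$ an $L$-box.
\begin{enumerate}[\rm(i)]
\item If all $\ell$-boxes in $\Lambda$ are good, then $\|R^\Lambda\|\le\ee^\ell$.
\item If $\Lambda$ does not contain $J$ disjoint bad $\ell$-boxes and
$\|R^\Lambda\|\le\exp(L^{1/8})$, then $\Lambda$ is good.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(H_\omega^\Lambda-E)u=f$. Each site $x\in\Lambda$ lies in an $\ell$-box
$\Lambda'\subset\Lambda$ at sup-distance at least $\ell/3$ from
$\Lambda\setminus\Lambda'$. Let $\zeta$ be a smooth cutoff which is $0$ near
$\Lambda\setminus\Lambda'$ and $1$ at distance $\ge2$ from it. Then
$\zeta u=R^{\Lambda'}(\zeta f+[-\Delta,\zeta]u)$. If $\Lambda'$ is good,
Caccioppoli's inequality yields
\begin{equation}\label{step}
\|\chi_xu\|\le\tfrac12\max_{|x'-x|_\infty\le2\ell}\|\chi_{x'}u\|
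+2\exp(\ell^{1/8})\|\chi_{\Lambda_{5\ell}(x)}f\| .
\end{equation}
Taking the maximum over $x$ gives
$\|u\|\le4L^{d/2}\exp(\ell^{1/8})\|f\|$, which proves (i).

In (ii), the bad $\ell$-boxes are covered by fewer than $J$ cubes of side
$3\ell$. Let $|x-y|_\infty\ge L/10$ and $f=\chi_yf$. There is a cubic shell
centered at $y$, of width $L/(50J)$, which separates $y$ from $x$ and meets no
bad $\ell$-box. Iterating \eqref{step} gives
$\|\chi_zu\|\le\ee^{-cL/\ell}\|u\|$ for the sites $z$ near the middle of the
shell. Let $\zeta$ pass there from $0$ inside to $1$ outside. Then
$\zeta u=R^\Lambda[-\Delta,\zeta]u$, so
\[
\|\chi_xu\|\le CL^d\|R^\Lambda\|^2\ee^{-cL/\ell}\|f\|\le\exp(-L^{1/2})\|f\| .
\qedhere
\]
\end{proof}

\begin{lem}\label{ind}
Let $L$ be large and $\kappa\ge\kappa_0$. If an $\ell$-box is bad at $E$ with
probability at most $\ell^{-\kappa}$, then an $L$-box is bad at $E$ with
probability at most $L^{-4\kappa}+\ee^{-\ell}$.
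\end{lem}

\begin{proof}
Partition $\Z^d$ into cubic blocks of $\ell^d$ sites. Call an $\ell$-box
\emph{suspect} if, for some possibly empty union $Y$ of blocks, its conditional
probability of being bad given $(s_n)_{n\notin Y}$ exceeds $\ell^{-\kappa/2}$.
Bad boxes are suspect. Being suspect depends only on the variables in the box.
Since a box meets at most $2^d$ blocks, Markov's inequality shows that it is
suspect with probability at most $C\ell^{-\kappa/2}$. So the $L$-box $\Lambda$
contains $J$ disjoint suspect boxes with probability at most
\[
(CL^d\ell^{-\kappa/2})^J\le\ell^{-\kappa J/5}\le L^{-4\kappa}.
\]

Suppose that it does not. At most $4^dJ$ blocks meet a suspect box in
$\Lambda$. Let $X$ be the set of their sites in $\Lambda$, so that
$|X|\le a:=\ell^{d+1}$. Resample the variables in $X$. The $\ell$-boxes in
$\Lambda$ which miss $X$ remain good. Each of the at most $8^dJ\ell^d$ others
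becomes bad with probability at most $\ell^{-\kappa/2}$, because it is either
resampled completely or not suspect. So some outcome $\bs^*$ makes all of them
good, and then $\|R^\Lambda(\bs^*)\|\le\ee^a$ by Lemma~\ref{det}(i).

For fixed $X$, the existence of $\bs^*$ which agrees with $\bs$ off $X$ and
satisfies this bound is a closed condition on $(s_n)_{n\notin X}$. There are at
most $L^C$ possible sets $X$, and $a^{d+5}\le L^{1/8}$. By Lemma~\ref{cartan}
and Fubini's theorem, $\|R^\Lambda(\bs)\|\le\exp(L^{1/8})$ outside a further
event of probability at most $L^C\ee^{-a}\le\ee^{-\ell}$. Now apply
Lemma~\ref{det}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $L_0$ be a large integer and $\delta=\frac18L_0^{-\alpha/2}$. Let $p_L$ be
the supremum over $E\in[-1,4\delta]$ of the probability that an $L$-box is bad
at $E$. Let $\tilde p_L$ be the probability that two given disjoint $L$-boxes
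are both bad at some $E\in I_0:=(-\frac12,2\delta)$.

First let $L_0\le L\le L_0^\alpha$. By \eqref{tail},
$H_\omega^\Lambda\ge L^{-1/2}$ with probability at least $1-L^{-\kappa_0}$. In
that case all $E\le4\delta$ are at distance at least $\frac12L^{-1/2}$ below the
spectrum. By the Combes--Thomas estimate the resolvent decays at rate
$cL^{-1/4}$, so $\Lambda$ is good at all these energies. Thus
$p_L,\tilde p_L\le L^{-\kappa_0}$ in this range. By Lemma~\ref{ind} and
induction, $p_L\le2L^{-4\kappa_0}$ for all $L>L_0^\alpha$. Repeated use of the
lemma gives $p_L=O(L^{-\kappa})$ for every $\kappa$.

For $L>L_0^\alpha$ we claim that
\begin{equation}\label{two}
\tilde p_L\le2(L^{2d}\tilde p_\ell)^{J/2}+CL^dp_L .
\end{equation}
The first term bounds the probability that one of the two boxes contains $J$
disjoint $\ell$-boxes which are bad at a common energy in $I_0$. Outside this
event, by Lemma~\ref{det}(ii), the boxes can both be bad at $E\in I_0$ only if
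both have an eigenvalue within $\eps_L=\exp(-L^{1/8})$ of $E$. Condition on the
first box. It has at most $CL^d$ eigenvalues $E'$ within $\eps_L$ of $I_0$. The
second box must then be bad at one of the energies $E'+j\eps_L$,
$j=-2,\dots,2$, and these lie in $[-1,4\delta]$. This proves \eqref{two}.

If $\tilde p_\ell\le\ell^{-\kappa}$ with $\kappa\ge\kappa_0$, the first term in
\eqref{two} is at most $2L^{-5\kappa}$. So the same induction gives
$\tilde p_L=O(L^{-\kappa})$ for every $\kappa$. The bounds on $p_L$ and
$\tilde p_L$ imply the hypotheses of Proposition~\ref{msa} with
$\Theta=\frac17$ and $\beta=\frac13$. As $[0,\delta]\subset I_0$, the theorem
follows.
\end{proof}

\section{Bernoulli potentials of arbitrary sign}\label{S4}

In both applications $V_0=0$, and we no longer normalize $E_0$. We assume:
\begin{enumerate}[{(B}1)]
\item $q$ is real and bounded, with compact support in $\Lambda_1$.
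\end{enumerate}
For $A\subset\Z^d$ put $q_A=\sum_{n\in A}q(\cdot-n)$. We call $q$
\emph{invisible} if $q=\Delta\varphi/\varphi$ for a positive function $\varphi$
which is constant outside a compact set. This is the exceptional class which
also appears in \cite{BLS1,KLNS}. An invisible $q$ satisfies $\int q\varphi=0$
and $\int q=\int|\nabla\log\varphi|^2$. So a non-zero $q$ is not invisible if it
has a fixed sign, or if $\int q\le0$.

\begin{thm}\label{T3}
Let $d\ge2$ and assume \emph{(B1)}. Let $H_\omega=-\Delta+q_A$, where the sites
belong to $A$ independently with a fixed probability in $(0,1)$. Then $E_0$ is
stable if and only if $q$ is invisible. For all other $q$, the bounds of
Theorem~\ref{T1}\emph{(b)} hold.
\end{thm}

Let $\cN$ be the radial fundamental solution, $\Delta\cN=\delta_0$.

\begin{lem}\label{invisible}
Suppose that $-\Delta+q_A\ge0$ for all finite $A\subset\Z^d$, and that
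$\Delta\varphi=q\varphi$ has a positive solution on $\R^d$ with
$\int q\varphi=0$. Then $q$ is invisible.
\end{lem}

\begin{proof}
Let $f=q\varphi$ and $w=\cN*f$. Since $\int f=0$, $w$ tends to zero at infinity
and has mean zero on large spheres. By Liouville's theorem $\varphi-w$ is a
positive constant, which we normalize to $1$. Suppose that $w$ does not vanish
near infinity. Then its multipole expansion begins with $P(\partial)\cN$, where
$P\ne0$ is a real harmonic polynomial, homogeneous of degree $l\ge1$. It follows
that
\[
I(n):=\int fw(\cdot-n)=(-1)^l\bigl(P(\partial)^2\cN\bigr)(n)+O(|n|^{1-d-2l}).
\]
The leading term is homogeneous of degree $2-d-2l$ and has mean zero on spheres.
It does not vanish identically. Otherwise $|\xi|^2$ would divide $P(\xi)^2$.
Being irreducible over $\R$ for $d\ge2$, it would then divide $P$, which is
impossible for a non-zero harmonic polynomial. So there are arbitrarily large
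$n\in\Z^d$ with $I(n)\le-c|n|^{2-d-2l}$.

For such $n$ let $u=1+\alpha w+\beta w(\cdot-n)$, where $\alpha=1+\beta w(-n)$
and $\beta=1+\alpha w(n)$. Note that $\alpha,\beta\to1$. On $\supp q$ we have
\[
u-\alpha\varphi=\beta\bigl(w(\cdot-n)-w(-n)\bigr)=O(|n|^{1-d-l}),
\]
and similarly on $n+\supp q$. We also have $\int|\nabla w|^2=-\int q\varphi^2$
and $\int\nabla w\cdot\nabla w(\cdot-n)=-I(n)=-I(-n)$. Therefore
\[
\int|\nabla u|^2+q_{\{0,n\}}u^2=2\alpha\beta I(n)+O(|n|^{2-2d-2l})<0
\]
for a suitable $n$. Cutting off $u-1$ far away, we keep this inequality and
achieve $u=1$ outside a ball. Place $J^d$ lattice translates of this ball, each
with its pair of scatterers, in a cubic array. Cut off the resulting function
outside the array. Its energy is at most $-cJ^d+CJ^{d-1}$, which is negative for
large $J$. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
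Let $q$ be invisible, with $\varphi=1$ near infinity. By harmonic continuation,
$\varphi=1$ outside the convex hull of $\supp q$. For periodic $A$, the product
$\prod_{n\in A}\varphi(\cdot-n)$ is then a positive periodic solution at energy
$0$. So all periodic configurations have ground state energy $0$.

Conversely, let $E_0$ be stable. The empty configuration shows that $E_0=0$. So
for $A=L\Z^d$ there is a positive periodic solution $\psi$ at energy $0$, with
$\psi(0)=1$. Integrating the equation over a period gives $\int q\psi=0$. Let
$L\to\infty$ along a subsequence and apply Lemma~\ref{invisible}.
\end{proof}

\section{Localization for the random displacement model}\label{S5}

We consider
\[
H_\omega=-\Delta+\sum_{n\in\Z^d}q(\cdot-n-s_n)
\]
under the following assumptions.
\begin{enumerate}[{(D}1)]
\item $q\ne0$ is real, bounded and compactly supported.
\item The $s_n\in\R^d$ are i.i.d.\ with a bounded, compactly supported density.
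The convex hull $S$ of its support satisfies $\supp q+S\subset\Lambda_1$.
\end{enumerate}

\begin{thm}\label{T4}
Let $d\ge2$ and assume \emph{(D1), (D2)}. Then $E_0$ is stable if and only if
$q$ is invisible. For all other $q$, the bounds of Theorem~\ref{T1}\emph{(b)}
hold, and $H_\omega$ is spectrally and dynamically localized near $E_0$ in the
sense of Theorem~\ref{T2}.
\end{thm}

Compared with \cite{KLNS}, we need no symmetry or smoothness of $q$, no
smoothness of the density, and no condition on the shape of its support. On the
other hand, \cite{KLNS} allows the obstacles to touch the cell boundary, and
obtains stronger tail and dynamical bounds in the symmetric case.

\begin{proof}
Translating $q$, we assume $0\in S$. Then (B1) holds. Let
$\mathcal Q=\prod_i[\alpha_i,\beta_i]$ be the smallest such box containing
$\supp q$. Choose $a<\frac12$ with $\mathcal Q+S\subset(-a,a)^d$.

\subsubsection*{Step 1}
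\emph{Assumption \emph{(A3)} holds.} Let $\zeta_i$ be continuous on $[-a,a]$,
equal to $0$ at $\pm a$ and to $1$ on $[\alpha_i,\beta_i]$, and affine in
between. On $[-a,a]^d$ put $\Phi_s(x)=(x_i+s_i\zeta_i(x_i))_i$. This map is
bi-Lipschitz uniformly in $s\in S$, and it preserves the boundary of
$[-a,a]^d$. Extend it by
\[
\Phi_s(\tau y)=\tau\,\Phi_{\vartheta(\tau)s}(y),\qquad
|y|_\infty=a,\quad1\le\tau\le\tfrac1{2a},
\]
where $\vartheta$ decreases linearly from $1$ to $0$. Then $\Phi_s$ is affine in
$s$ and fixes $\partial\Lambda_1$. It acts on $\mathcal Q$ as translation by
$s$, so $q(\Phi_s(x)-s)=q(x)$ for all $x$. This proves (A3).

If $q$ is invisible, the product used in the proof of Theorem~\ref{T3} shows
that $E_0$ is stable. By Theorems~\ref{T1} and \ref{T2}, it remains to prove the
converse. From now on let $E_0$ be stable.

\subsubsection*{Step 2}
\emph{For every finite $A\subset\Z^d$ there is a positive solution of
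$(-\Delta+q_A)\Psi=E_0\Psi$ on $\R^d$ such that}
\begin{equation}\label{force}
\int q(\cdot-n)\Psi\nabla\Psi=0\quad\text{for all }n\in A .
\end{equation}
Consider the open set of $L^d$-tuples $(x_j)$ in $\R^d/L\Z^d$ for which the
boxes $x_j+\mathcal Q$ are disjoint. Let $\mathcal U$ be its connected component
containing the tuples $(n+s_n)$, $s_n\in S$. The lowest eigenvalue of
$-\Delta+\sum_jq(\cdot-x_j)$ on the torus is simple. It is real analytic on
$\mathcal U$, since small motions of the boxes can be undone by a change of
variables which is affine in the $x_j$. By stability it equals $E_0$ on a set of
positive measure, and hence on all of $\mathcal U$. If $\Psi$ is the ground
state at a point of $\mathcal U$, the variational principle shows that
$x\mapsto\int q(\cdot-x)\Psi^2$ has a local minimum at each $x_j$. Thus
$\int q(\cdot-x_j)\Psi\nabla\Psi=0$.

Start from the points $n\in\{0,\dots,L-1\}^d$ and contract them by a fixed factor
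slightly below $1$. This stays in $\mathcal U$ and opens an empty slab of width
$cL$. From an adjacent face, slide a row of $|A|$ points to the middle of the
slab. These points can be rearranged into a translate of $A$ inside a region of
size independent of $L$. Indeed, since $d\ge2$, the two arrangements are joined
by a path along which the points stay distinct. We first dilate, then follow the
dilated path, and then contract. Now let $L\to\infty$. By (P2), the translated
and normalized ground states have a limit point $\Psi$ as required.

In particular, by (P3), $-\Delta+q_A\ge E_0$ for all finite $A$. Hence
$E_0\le0$.

\subsubsection*{Step 3}
\emph{We have $E_0=0$.} The Bernoulli model of Section~\ref{S4} has the same
spectral bottom $E_0$. This follows from Step~2, since the full lattice belongs
to $\mathcal U$. Suppose that $E_0<0$. Then Section~\ref{S2} applies to the
Bernoulli model, with $F$ the empty configuration. After the energy shift,
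$G=(-\Delta+|E_0|)^{-1}$, $\psi_k=\ee^{k\cdot x}$ and $\Xi=\{|k|^2=|E_0|\}$.

Apply Lemma~\ref{array} to $F$ and the defects of Proposition~\ref{master},
using the solutions of Step~2. Equation \eqref{force} passes to the limit. With
$f_i=T_{D_i}h_i$, \eqref{LS} gives
\[
0=\int f_i\nabla h_i^{D_i}=\int f_i\nabla h_i-\int f_i\nabla Gf_i
=k\,t_{D_i}(\psi_k,\psi_k)+O(\eps),
\]
because $\nabla G$ is antisymmetric. For small $\eps$ this contradicts
Proposition~\ref{master}.

\subsubsection*{Step 4}
\emph{$q$ is invisible.} Take $\Psi$ from Step~2 for $A=\{0,n\}$, and put
$f=q\Psi$ and $f'=q(\cdot-n)\Psi$. The harmonic function $\Psi-\cN*(f+f')$ is
bounded below by $-C\log(2+|x|)$, so it is constant. As $\nabla\cN$ is odd,
\eqref{force} gives
\[
\iint f(x)\nabla\cN(x-y)f'(y)\,\dd x\,\dd y=0 .
\]
Divide by $\Psi(0)\Psi(n)|n|^{1-d}$ and let $n\to\infty$ along a coordinate
axis. Along a subsequence, $\Psi/\Psi(0)$ and $\Psi(\cdot+n)/\Psi(n)$ converge to
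positive solutions $\varphi$ and $\varphi'$ of $\Delta\varphi=q\varphi$. We obtain
$(\int q\varphi)(\int q\varphi')=0$. So Lemma~\ref{invisible} applies to one of
them.
\end{proof}

\appendix
\section{Tools from the literature}

\subsection{Positive solutions}\label{AP}

Let $H=-\Delta+V$ with $V$ real and bounded, and let $\cE$ be its form. The
constants below depend only on $d$ and a bound for $\|V\|_\infty$. For
(P1)--(P3) see \cite[Part~C]{Si}.
\begin{enumerate}[{(P}1)]
\item If $H\ge0$, then $H\psi=0$ has a positive solution on $\R^d$.
\item (Harnack's inequality and regularity.) A positive solution in
$\Lambda_\rho(x)$ satisfies $|\nabla\log\psi(x)|\le C(\rho)$. In particular,
$|\nabla\log\psi|\le C_0$ for positive solutions on $\R^d$. Positive solutions
normalized at a point form a precompact set in $C^1_{\rm loc}$.
\item If $\psi$ is a positive solution on $\R^d$ and $\phi\in H^1$ has compact
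support, then
\[
\cE(\phi)=\int|\nabla\phi-\phi\nabla\log\psi|^2=\int\psi^2|\nabla(\phi/\psi)|^2 .
\]
\item Let $\inf\sigma(H)>0$. If $u\in H^1_{\rm loc}$ is continuous, $Hu\ge0$ on
$\{u<0\}$, and the negative part $u_-$ is in $L^2$, then $u\ge0$.
\end{enumerate}
For (P4), note that $u_-$ is a subsolution. Hence
$\cE(\zeta u_-)\le\int|\nabla\zeta|^2u_-^2$ for every cutoff $\zeta$, and we
let $\zeta\uparrow1$ with $\|\nabla\zeta\|_\infty\to0$.

\subsection{Positive Bloch solutions}\label{AF}

Let $V$ also be $\Gamma$-periodic. The following facts go back to Agmon
\cite{Ag}; see also \cite[Chapter~8]{Pi}. For $k\in\R^d$, the operator
$L(k)=\ee^{-k\cdot x}H\ee^{k\cdot x}$ on $\R^d/\Gamma$ has exactly one
eigenvalue $\lambda(k)$ with a positive eigenfunction $u_k$. This eigenvalue is
algebraically simple, and $L(k)^*=L(-k)$. With the normalization $u_k(0)=1$,
both $\lambda(k)$ and $u_k$ are real analytic in $k$. The function $\lambda$ is
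even and strictly concave, and $\lambda(0)=\inf\sigma(H)$. Every positive
solution of $H\psi=0$ on $\R^d$ is the integral of the functions
$\ee^{k\cdot x}u_k$ against a finite positive measure on $\{\lambda=0\}$.

\subsection{Cartan's estimate}\label{AC}

Let $f$ be holomorphic in the complex $\varrho$-neighborhood of $[0,1]$, with
$f(0)=1$ and $|f|\le\ee^A$, where $A\ge1$. Then for all $\tau>0$
\[
\bigl|\{t\in[0,1]:|f(t)|<\ee^{-\tau A}\}\bigr|\le C\ee^{-c\tau},
\]
with $c$ and $C$ depending only on $\varrho$. This is the minimum modulus
estimate of \cite[Lecture~11]{Le}, transferred from the disc by a conformal map.

\subsection{Multiscale analysis}

We use the following special case of \cite[Sections~3.2--3.4]{St} and
\cite[Theorem~3.1, Corollary~3.2]{DS}.

\begin{prop}\label{msa}
Assume \emph{(A1)} and \emph{(A2)} with $r=1$. Let $I_0$ be a bounded open
interval and $0<2\Theta<\beta<1$. Suppose that for every $\kappa>0$ the
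following holds for all sufficiently large odd $L$ and all cubes of side $L$
centered in $\Z^d$.
\begin{enumerate}[\rm(i)]
\item For each $E\in I_0$,
$\PP\bigl(\dist(E,\sigma(H_\omega^\Lambda))\le\exp(-L^\Theta)\bigr)\le L^{-\kappa}$.
\item Let $3$ divide $L$, and let two disjoint cubes be given. With probability
at least $1-L^{-\kappa}$, for every $E\in I_0$ one of them, $\Lambda_L(x)$,
satisfies
\[
\bigl\|\chi_{\Lambda_L(x)\setminus\Lambda_{L-2}(x)}
(H_\omega^{\Lambda_L(x)}-E)^{-1}\chi_{\Lambda_{L/3}(x)}\bigr\|\le\exp(-L^\beta).
\]
\end{enumerate}
Then \emph{(a)} and \emph{(b)} of Theorem~\ref{T2} hold for every compact
interval $I\subset I_0$.
\end{prop}

\end{document}
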